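\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\e}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Level Splitting and the Absence of Accidental Degeneracy\\ in Symmetric Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a generic Laplacian or Schr\"odinger operator with a prescribed finite symmetry group has no accidental degeneracy: each real eigenspace is an irreducible representation. For Laplacians this settles a conjecture of Zelditch. The result extends to a large class of compact Lie group actions, including all principal bundles over a base of dimension at least two. In addition, the distinct nonzero eigenvalues are generically algebraically independent, and the perturbation may be confined to any invariant open set.
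\end{abstract}

\section{Introduction}

This paper concerns the multiplicity of energy levels in a quantum system with symmetry. If a group $G$ commutes with the Hamiltonian, then each eigenspace is a representation of $G$, so some degeneracy may be forced. Degeneracy beyond that of a single irreducible representation is called \emph{accidental}. It has been a working rule since Wigner \cite{Wigner} that a typical symmetric perturbation removes all accidental degeneracy; see also Arnold \cite{Arnold}. Zelditch \cite{Zelditch} formulated the rule as a conjecture for Laplacians invariant under a finite group. The corresponding question for compact groups appears in Yau's list of open problems \cite{Yau}.

A simple instance of such level splitting appears in a model of Mavi and Schenker \cite{MS}. They take two copies of a localized Anderson model, with the same potential, and couple them at one site. The exchange symmetry reduces the system to an even and an odd sector, which have the same spectrum until the coupling is turned on. An eigenfunction may be exponentially small at the coupling site, but it does not vanish there, and this suffices to split its level. Every eigenfunction then has a pure symmetry type, and over very long times a localized state can tunnel from one copy to the other.

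We show that this phenomenon, the splitting of all levels by a perturbation confined to a small region, occurs for every finite group and for many continuous ones. There is one obstacle. The coupling in \cite{MS} contains the exchange operator, so it enters the two sectors with opposite signs. A change of metric or potential acts by the same local formula in every sector, and may fail to separate them at first order.

The way around the obstacle is easy to describe. Suppose two invariant subspaces stay at a common energy under all symmetric perturbations of the potential. Let $K(x,y)$ be the difference of their normalized reproducing kernels. First order perturbation theory gives $K(x,x)=0$, and this identity must itself survive perturbation. We therefore add a potential oscillating at a large wave number $\tau$. Successive terms in the response, expanded in $1/\tau$, contain successive derivatives of $K$ across the diagonal. All of these must vanish, which contradicts unique continuation.

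The systems we study are as follows. Let $M$ be a closed connected manifold of dimension $N$, on which a compact Lie group $G$ acts smoothly. Let
\begin{equation}
H \ = \ -\Delta_g + V ,
\end{equation}
where the metric $g$ and the real potential $V$ are smooth and $G$-invariant. Eigenspaces always consist of real functions, and irreducibility is over $\R$.

\subsection{Relation to earlier work}

For trivial $G$, generic simplicity of the spectrum is due to Albert \cite{Albert} and Uhlenbeck \cite{Uhlenbeck}. Generic non-resonance of eigenvalues, again without symmetry, is studied in \cite{PS,MaS}. Zelditch \cite{Zelditch} proved his conjecture for free actions of finite groups whose irreducible representations all have dimension at most $N$. For groups of positive dimension there are results on circle bundles over surfaces \cite{JZ}, on warped products \cite{MG}, and on free torus actions \cite{CJLS}. Transitive actions, where there are only finitely many parameters, are treated in \cite{Schueth,PR}. For these the rule can fail \cite{PR}.

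The idea of extracting local information from rapidly oscillating test functions is due to Henry \cite{Henry}, in the setting of boundary perturbations. See Pereira \cite{Pereira} for symmetric domains. What we add is an argument that reaches derivatives of every order, so that no bound on the dimension of a representation is needed. We know of no earlier proof of the theorems below, although we have not surveyed the most recent preprints on this question.

\section{Main Results}

We first recall the local structure of the action \cite[Ch.~IV]{Bredon}. Let $G_x$ be the stabilizer of $x$. An open dense set of points $x$ lie on \emph{principal orbits}. Each such point has arbitrarily small invariant neighborhoods of the form $G/G_x\times B$, where $B\subset\R^n$ is a ball on which $G$ acts trivially. We call these \emph{tubes}. The number $n$ is the \emph{cohomogeneity}. For any invariant metric there is an orthogonal decomposition
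\[
T_xM \ = \ \fm\oplus\fn ,
\]
where $\fm$ is tangent to the orbit, $\dim\fn=n$, and $G_x$ fixes $\fn$ pointwise.

\begin{definition}
The action is \emph{quadratic} if, at points of principal orbits, the algebra of $G_x$-invariant polynomials on $\fm$ is generated by elements of degree at most two.
\end{definition}

Actions of finite groups are quadratic, since $\fm=0$, and for them $n=N$. Actions of abelian groups and free actions are quadratic, since $G_x$ acts trivially on $\fm$. An action is also quadratic if $G_x$ is transitive on the unit sphere of $\fm$.

The non-vanishing statement that we need is the classical strong unique continuation theorem.

\begin{theorem}[Aronszajn \cite{Aronszajn}]\label{ucp}
If $Hu=\lambda u$ on $M$ and $u$ vanishes to infinite order at one point, then $u=0$.
\end{theorem}

Fix a nonempty invariant open set $O\subset M$. It may be all of $M$ or a thin neighborhood of one orbit. We consider two parameter spaces $\cP$, each a Baire space in the $C^\infty$ topology.
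\begin{itemize}
\item[(M)] $V=0$, and $\cP$ consists of the invariant metrics that agree with a given one outside $O$.
\item[(V)] $g$ is fixed, and $\cP$ consists of the invariant potentials that agree with a given one outside $O$.
\end{itemize}

\begin{theorem}\label{mainM}
Suppose the action is quadratic and has cohomogeneity $n\ge2$. Then for a residual set of metrics in \textup{(M)},
\begin{enumerate}
\item every eigenspace of $-\Delta_g$ is an irreducible representation of $G$;
\item the distinct nonzero eigenvalues are algebraically independent over $\mathbb Q$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{mainV}
Suppose $G$ is finite and $N\ge1$. Then for a residual set of potentials in \textup{(V)}, every eigenspace of $H$ is irreducible and the distinct eigenvalues are algebraically independent over $\mathbb Q$.
\end{theorem}

As in \cite{MS}, level splitting leads to tunneling. In the present setting it applies to all states at once.

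\begin{corollary}\label{tunnel}
Let $\gamma$ be a central element of $G$ with $\gamma^2=1$, and let $(\Theta\psi)(x)=\psi(\gamma x)$. If $H$ belongs to either residual set above, then there are times $t_k\to\infty$ such that $\e^{-\im t_kH}\to\Theta$ strongly.
\end{corollary}

For groups of positive dimension some hypothesis on the action is needed.

\begin{proposition}\label{example}
For every $n\ge2$ there is an action of cohomogeneity $n$ for which every invariant Laplacian has a reducible eigenspace.
\end{proposition}

\begin{remarks}~
\begin{enumerate}
\item Part 1 of Theorem \ref{mainM} contains Zelditch's conjecture for all finite groups and all $N\ge2$, and the action need not be free. It also covers every principal bundle with compact structure group over a base of dimension at least two.
\item We do not treat invariant metrics in cohomogeneity zero or one, and we do not classify the non-quadratic actions for which the conclusion holds. The proof gives no lower bound on the splittings.
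\end{enumerate}
\end{remarks}

In Section \ref{sec:main} we reduce the main theorems to a technical statement, Theorem \ref{key}, about kernels that first order perturbation theory cannot detect. Section \ref{sec:key} proves that statement. Appendix \ref{app} contains the proofs of a routine asymptotic expansion and of Proposition \ref{example}.

\section{Proof of the main theorems}\label{sec:main}

\subsection{Perturbation of eigenspaces}

We write $h$ for a point of $\cP$, and $\mu_0(h)\le\mu_1(h)\le\cdots$ for the eigenvalues with multiplicity. These are continuous in $h$, so the multiplicity of $\mu_i$ is upper semicontinuous. Let $\cO_\ell\subset\cP$ be the open set on which the multiplicities of $\mu_0,\dots,\mu_\ell$ are locally constant. Any nonempty open set contains a point that minimizes the sum of these multiplicities, and that point lies in $\cO_\ell$. Thus $\cO_\ell$ is dense.

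Fix $h_0\in\cO_\ell$. Let $\lambda_1<\dots<\lambda_r$ be the distinct values among $\mu_0,\dots,\mu_\ell$, where in case (M) we omit the simple eigenvalue $0$. Near $h_0$ they continue as distinct eigenvalues $\lambda_j(h)$ with constant multiplicities $d_j$. Let $E_j$ be the eigenspace, $\Pi_j$ the spectral projection, and $R_j=(H-\lambda_j)^{-1}(1-\Pi_j)$ the reduced resolvent. Choose a basis $(f_{ja})_a$ of $E_j(h_0)$ and put
\[
e_{ja}(h)=\Pi_j(h)f_{ja},\qquad \Gamma^j_{ab}(h)=\int_M e_{ja}\,e_{jb}\,dv_g .
\]
For $h$ near $h_0$, the $e_{ja}$ form a basis of $E_j(h)$. Below, $\cU$ denotes any nonempty open set of such $h$.

Fix a tube $U\subset O$. A \emph{direction} at $h$ is one of the paths
\[
V_s=V+sf \quad\text{in case (V)},\qquad g_s^{-1}=g^{-1}+sS \quad\text{in case (M)}.
\]
Here the function $f$ and the symmetric tensor field $S$ are invariant and have compact support in $U$. A dot denotes $d/ds$ at $s=0$. In case (V) we have $\dot H=f$. In case (M) the volume density has logarithmic derivative $-\frac12\tr S$, so that
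\begin{equation}\label{Hdot}
\dot Hu \ = \ -\dv(S\,du)+\tfrac12\langle d(\tr S),du\rangle .
\end{equation}
By analytic perturbation theory \cite{Kato} and elliptic regularity, $\lambda_j$ and $e_{ja}$ are smooth in $s$, the latter with values in $C^\infty(M)$. Moreover
\begin{equation}\label{first}
\Pi_j\dot H\Pi_j=\dot\lambda_j\Pi_j,\qquad
\dot\Pi_j=-R_j\dot H\Pi_j-\Pi_j\dot HR_j .
\end{equation}
The first identity follows by differentiating $H\Pi_j=\lambda_j\Pi_j$, and the second by differentiating the contour integral for $\Pi_j$.

\subsection{Invisible kernels}

By a \emph{kernel} we mean a function on $M\times M$ of the form
\begin{equation}\label{kernel}
K(x,y) \ = \ \sum_{j}\sum_{a,b}C^j_{ab}\,e_{ja}(x)\,e_{jb}(y),
\end{equation}
with real symmetric matrices $C^j$, such that $K(\gamma x,\gamma y)=K(x,y)$ for all $\gamma\in G$. We write $HK$ for the kernel with matrices $\lambda_jC^j$. In both cases (M) and (V), $K=0$ if and only if every $C^j=0$. In case (M), $HK=0$ implies $K=0$, since each $\lambda_j\neq0$.

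\begin{definition}
A family of kernels $(K_h)_{h\in\cU}$ is \emph{admissible} if the $C^j$ are smooth functions of the eigenvalues $\lambda_i(h)$ and the matrices $\Gamma^i(h)$. It is \emph{invisible} if, for every $h\in\cU$ and every direction at $h$,
\begin{equation}\label{invisible}
\sum_{j,a,b}C^j_{ab}\int_M e_{ja}\,\dot He_{jb}\,dv_g \ = \ 0 .
\end{equation}
\end{definition}

\begin{theorem}\label{key}
Under the hypotheses of Theorem \ref{mainM} or Theorem \ref{mainV}, an admissible invisible family of kernels vanishes identically.
\end{theorem}

The proof is given in Section \ref{sec:key}. We first derive the main results.

\begin{proof}[Proof of Theorems \ref{mainM} and \ref{mainV}]
Let $P_j$ be the reproducing kernel of $E_j(h)$. Its coefficient matrix is $(\Gamma^j)^{-1}$. By \eqref{first}, the left side of \eqref{invisible} for the kernel $P_j/d_j$ equals $\dot\lambda_j$.

Suppose $E_j(h_0)$ has an invariant subspace $E'$ of dimension $0<d'<d_j$. Choose the basis so that its first $d'$ elements span $E'$. Since $\Pi_j(h)$ commutes with $G$, the subspace $\Pi_j(h)E'$ is invariant. Its reproducing kernel $P'$ has as coefficient matrix the inverse of the upper $d'\times d'$ block of $\Gamma^j$, extended by zero. By \eqref{first}, the left side of \eqref{invisible} for $P'/d'$ also equals $\dot\lambda_j$. Hence
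\[
K=P'/d'-P_j/d_j
\]
is admissible, invisible and nonzero. This contradicts Theorem \ref{key}. So the eigenspaces of $\mu_0,\dots,\mu_\ell$ are irreducible throughout $\cO_\ell$.

Next suppose that a real polynomial $F$ satisfies $F(\lambda_1,\dots,\lambda_r)=0$ on some $\cU$. Then
\[
K=\sum_j\partial_jF(\lambda_1,\dots,\lambda_r)\,P_j/d_j
\]
is admissible and invisible. By Theorem \ref{key}, each $\partial_jF$ vanishes at $(\lambda_1,\dots,\lambda_r)$ throughout $\cU$. Iterating, all derivatives of $F$ vanish there, so $F=0$. It follows that, for a nonzero integer polynomial $F$, the set of $h\in\cO_\ell$ at which $F(\lambda_1,\dots,\lambda_r)=0$ is relatively closed and has empty interior. Removing these countably many nowhere dense sets from $\bigcap_\ell\cO_\ell$ leaves the desired residual set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tunnel}]
The $\pm1$ eigenspaces of $\Theta$ are $G$-invariant, so $\Theta$ acts by a sign on each eigenspace of $H$. In case (M) the sign is $+1$ at the eigenvalue $0$. The remaining eigenvalues are rationally independent. By Kronecker's theorem there is $t_k>k$ such that, for each of the first $k$ distinct eigenvalues $\lambda$, the phase $\e^{-\im t_k\lambda}$ is within $1/k$ of the corresponding sign. Strong convergence follows because the eigenfunctions span a dense subspace.
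\end{proof}

\section{Proof of Theorem \ref{key}}\label{sec:key}

\subsection{Response to an oscillating perturbation}

Fix $h\in\cU$, a point $x_0\in U$ and a unit vector $\eta\in\fn$ at $x_0$. We use coordinates centered at $x_0$ in which the metric at $x_0$ is Euclidean, and we identify vectors with covectors there. Choose an invariant function $\phi$ on $U$, affine in the variable of $B$, with $\phi(x_0)=0$ and $d\phi(x_0)=\eta$. Then $d\phi\ne0$ on $U$. Write $D=-\im\partial$, let $k$ be the corresponding symbol variable, and put $t=\eta\cdot k$.

Consider operators of the form
\begin{equation}\label{W}
W_\tau \ = \ \e^{\im\tau\phi}\sum_{q=0}^{\nu}\tau^{\nu-q}B_q ,
\end{equation}
where $B_q$ is a differential operator of order at most $q$ with coefficients compactly supported in $U$. Let $b(k)$ be the sum over $q$ of the order $q$ symbols of $B_q$ at $x_0$.

Derivatives are linear in the direction, so we may use the complex directions $\e^{\im\tau\phi}f$ and $\e^{\im\tau\phi}S$. For these $\dot H$ has the form \eqref{W}. We need two cases.
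\begin{itemize}
\item For $W_\tau=\e^{\im\tau\phi}f$ with $f(x_0)=1$, we have $\nu=0$ and $b=1$.
\item For the direction $\e^{\im\tau\phi}S$ with $S\eta=0$ at $x_0$, eq.\ \eqref{Hdot} gives $\nu=2$, $B_0=0$ and
\begin{equation}\label{bS}
b(k)=S(k,k)-\tfrac12(\tr S)\,t .
\end{equation}
\end{itemize}
Every $G_{x_0}$-invariant symmetric tensor at $x_0$ extends to an invariant tensor field with compact support in the tube. So all such tensors with $S\eta=0$ are available in the second case.

\begin{lemma}\label{wkb}
There are differential operators $A_q$ of order at most $q$, supported in $U$ and independent of $j$, such that for $u\in E_j$
\[
R_jW_\tau u \ \sim \ \e^{\im\tau\phi}\sum_{q\ge0}\tau^{\nu-2-q}A_qu \qquad(\tau\to\infty).
\]
That is, in any $C^l$ norm, a sufficiently long partial sum leaves an error smaller than any prescribed power of $1/\tau$. The order $q$ symbols of $A_q$ at $x_0$ are the homogeneous terms of the formal power series
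\[
a(k)=\frac{b(k)}{1+2t}.
\]
\end{lemma}

This is a WKB expansion, proved in Appendix \ref{app}. Its important feature is that the $A_q$ do not depend on the eigenvalue. For a kernel $K$ as in \eqref{kernel}, define
\[
K^\tau \ = \ \sum_{j,a,b}C^j_{ab}\,\bigl[(R_jW_\tau e_{ja})\otimes e_{jb}+e_{ja}\otimes(R_jW_\tau e_{jb})\bigr].
\]

\begin{lemma}\label{vary}
Consider an admissible family and an oscillating direction with $\dot H=W_\tau$. Then $\dot\lambda_j$ and $\dot C^j$ are $O(\tau^{-\infty})$. In every $C^l$ norm,
\[
\dot e_{ja}=-R_jW_\tau e_{ja}+O(\tau^{-\infty}),\qquad \dot K=-K^\tau+O(\tau^{-\infty}).
\]
\end{lemma}

\begin{proof}
Since $d\phi\neq0$, integration by parts gives $\int uW_\tau v\,dv_g=O(\tau^{-\infty})$ for fixed smooth $u$ and $v$. By \eqref{first}, this proves the claim for $\dot\lambda_j$. It also shows that $\Pi_jW_\tau R_jf_{ja}=O(\tau^{-\infty})$, which proves the claim for $\dot e_{ja}$. The range of $R_j$ is orthogonal to $E_j$, and the variation of the volume density is either zero or carries the factor $\e^{\im\tau\phi}$. Hence $\dot\Gamma^j=O(\tau^{-\infty})$. Admissibility gives the claim for $\dot C^j$, and the formula for $\dot K$ follows.
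\end{proof}

We say that a function $K$ on $M\times M$ \emph{vanishes to order $m$ over $U$} if, for each $x\in U$, all derivatives of $K(x,\cdot)$ of order less than $m$ vanish at $x$. In that case let $p$ be the degree $m$ Taylor term of $K(x_0,\cdot)$ at $x_0$. It is a homogeneous polynomial on $T_{x_0}M$, and in coordinates
\begin{equation}\label{scale}
\tau^mK(x/\tau,y/\tau)\ \to\ p(y-x)\qquad\text{in }C^\infty_{\rm loc}.
\end{equation}
If $K$ is a kernel, then $p$ is $G_{x_0}$-invariant. Also $p(z)=p(-z)$, because $K$ is symmetric. Thus $m$ is even whenever $p\neq0$.

\begin{lemma}\label{finite}
A nonzero kernel does not vanish to every order over $U$.
\end{lemma}

\begin{proof}
Suppose $K(x,\cdot)$ vanishes to infinite order at $x$ for every $x\in U$. Applying $\prod_{i\ne j}(H-\lambda_i)$ in the second variable, we see that the eigenfunction $\sum_{a,b}C^j_{ab}e_{ja}(x)e_{jb}$ vanishes to infinite order at $x$. It is zero by Theorem \ref{ucp}. So for each $b$, the eigenfunction $\sum_aC^j_{ab}e_{ja}$ vanishes on $U$. A second application of Theorem \ref{ucp} gives $C^j=0$.
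\end{proof}

The next lemma reduces the response of a kernel to a constant coefficient calculation.

\begin{lemma}\label{blowup}
If the kernel $K$ vanishes to order $m\ge0$ over $U$, then in $C^\infty_{\rm loc}$
\[
\tau^{m+2-\nu}K^\tau(0,z/\tau)\ \to\ \Phi(z):=a(-D)p(z)+\e^{\im\eta\cdot z}\,a(D)p(z).
\]
Only finitely many terms of the series $a$ contribute, since $p$ is a polynomial.
\end{lemma}

\begin{proof}
Because the $A_q$ do not depend on $j$, Lemma \ref{wkb} gives
\[
\tau^{m+2-\nu}K^\tau(x,y)\ \sim\ \sum_q\tau^{m-q}\bigl[\e^{\im\tau\phi(x)}A_q^xK+\e^{\im\tau\phi(y)}A_q^yK\bigr](x,y),
\]
where the superscript indicates the variable on which $A_q$ acts. Truncate the sum so that the error tends to zero in $C^l$. In the rescaled variables, $\tau^{-q}A_q$ converges to its order $q$ part with coefficients frozen at $x_0$. Also $\phi(0)=0$ and $\tau\phi(z/\tau)\to\eta\cdot z$. The claim now follows from \eqref{scale}.
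\end{proof}

\subsection{Potentials and surfaces}

\begin{lemma}\label{scalar}
Suppose $n=N$. Let $L$ be a kernel such that $L^\tau(x_0,x_0)=O(\tau^{-\infty})$ for all $x_0\in U$ and all $\eta$, where $W_\tau=\e^{\im\tau\phi}f$ with $f$ invariant and $f(x_0)=1$. Then $L=0$.
\end{lemma}

\begin{proof}
If $L\neq0$, Lemma \ref{finite} gives a largest $m\ge0$ such that $L$ vanishes to order $m$ over $U$. Choose $x_0$ with $p\ne0$, so that $m$ is even. Here
\[
a(k)+a(-k)=\frac{2}{1-4t^2}.
\]
By Lemma \ref{blowup},
\[
0=\Phi(0)=2(-2\im\,\partial_\eta)^mp=2(-2\im)^m\,m!\,p(\eta).
\]
Since $\fn=T_{x_0}M$, this holds for every unit vector $\eta$. Thus $p=0$, a contradiction.
\end{proof}

In case (V), eq.\ \eqref{invisible} says that $\int f(x)K_h(x,x)\,dv_g=0$ for all invariant $f$ supported in $U$. The function $K_h(x,x)$ is itself invariant, so it vanishes on $U$ for every $h\in\cU$. Hence $\dot K(x_0,x_0)=0$ in every direction. Lemmas \ref{vary} and \ref{scalar} give $K_h=0$, which proves Theorem \ref{key} in this case.

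In case (M), set $L=HK$. This is again an admissible family. Define on $M$
\[
\rho(x)=L(x,x),\qquad T=\sum_{j,a,b}C^j_{ab}\,de_{ja}\otimes de_{jb}.
\]
Inserting \eqref{Hdot} in \eqref{invisible} and integrating by parts, we obtain
\[
\int_M\Bigl[\langle S,T\rangle-\tfrac12(\tr S)(\tr T-\rho)\Bigr]dv_g=0 .
\]
Since $T$ and $\rho$ are invariant, $T=\frac12(\tr T-\rho)\,g$ on $U$. Taking the trace yields $(N-2)\tr T=N\rho$. Therefore
\begin{equation}\label{stress}
(N-2)\,T=\rho\,g\qquad\text{on }U,\quad\text{for every }g\in\cU .
\end{equation}

Suppose $N=2$. Then $n=2$, and \eqref{stress} shows that $\rho=0$ on $U$ for every $g\in\cU$. In the direction $\e^{\im\tau\phi}fg^{-1}$, eq.\ \eqref{Hdot} gives $\dot H=\e^{\im\tau\phi}fH$. Lemma \ref{vary} then yields
\[
0=\dot L(x_0,x_0)=-(HL)^\tau(x_0,x_0)+O(\tau^{-\infty}),
\]
where $(HL)^\tau$ is formed with $W_\tau=\e^{\im\tau\phi}f$. By Lemma \ref{scalar}, $HL=0$, and so $K=0$.

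\subsection{Metrics in dimension at least three}

Now let $N\ge3$. We first show that $\rho$ vanishes on $U$.

Since $n\ge2$, there is a unit vector $\xi\in\fn$ orthogonal to $\eta$. Take the direction $\e^{\im\tau\phi}S$ with $S=\xi\otimes\xi$ at $x_0$. By \eqref{bS} and Lemma \ref{wkb}, $A_0=0$ and the first order part of $A_1$ at $x_0$ is $\frac{\im}{2}\partial_\eta$. In fact $A_1=B_1/|d\phi|^2$ (see \eqref{rec}), so $A_1$ has no term of order zero. Lemma \ref{vary} gives, at $x_0$,
\[
\dot e_{ja}=O(1/\tau),\qquad \partial_\eta\dot e_{ja}=\tfrac12\,\partial_\eta e_{ja}+O(1/\tau).
\]
Consequently
\[
\dot\rho=O(1/\tau),\qquad \dot T(\eta,\eta)=T(\eta,\eta)+O(1/\tau),\qquad \dot g(\eta,\eta)=0 .
\]
Differentiate \eqref{stress}, evaluate on $(\eta,\eta)$, and let $\tau\to\infty$. This gives $T(\eta,\eta)=0$, and hence $\rho(x_0)=0$. Thus $L_g$ vanishes to order one over $U$ for every $g\in\cU$.

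Suppose the family $K$ is not identically zero. By Lemma \ref{finite} there is a largest $m$ such that $L_g$ vanishes to order $m$ over $U$ \emph{for every} $g\in\cU$. Choose $g$ and $x_0$ for which the Taylor term $p$ is nonzero. Then $m$ is even and $m\ge2$.

By the choice of $m$, the derivative $\dot L$ in any direction also vanishes to order $m$ over $U$. Lemmas \ref{vary} and \ref{blowup} therefore imply $\Phi(z)=O(|z|^m)$ as $z\to0$. For the symbol \eqref{bS},
\[
a(k)+a(-k)=\frac{2\bigl(S(k,k)+(\tr S)\,t^2\bigr)}{1-4t^2}.
\]
On the hyperplane $\eta^\perp$ we have $\e^{\im\eta\cdot z}=1$. There $\Phi=(a(D)+a(-D))p$ is a polynomial of degree at most $m-2$, so it must vanish identically. Write $S(\partial)=\sum S^{ab}\partial_a\partial_b$. The part of degree $m-2$ gives
\begin{equation}\label{cond}
\bigl(S(\partial)+(\tr S)\,\partial_\eta^2\bigr)p=0\qquad\text{on }\eta^\perp .
\end{equation}
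This holds for every unit $\eta\in\fn$ and every $G_{x_0}$-invariant $S$ with $S\eta=0$. The following lemma supplies a contradiction and completes the proof of Theorem \ref{key}.

\begin{lemma}
Suppose the action is quadratic, $n\ge2$ and $N\ge3$. If a real $G_{x_0}$-invariant polynomial $p$, homogeneous of even degree $m\ge2$, satisfies \eqref{cond} for all such $\eta$ and $S$, then $p=0$.
\end{lemma}

\begin{proof}
Write $z=(y,v)$ with $y\in\fn$ and $v\in\fm$.

\emph{Step 1.} Let $\xi,\eta\in\fn$ be orthonormal. Taking $S=\xi\otimes\xi$ shows that $(\partial_\xi^2+\partial_\eta^2)p=0$ on $\eta^\perp$. This operator depends only on the plane spanned by $\xi$ and $\eta$, and every $z$ is orthogonal to some unit vector in that plane. Hence
\begin{equation}\label{plane}
(\partial_\xi^2+\partial_\eta^2)p=0\qquad\text{everywhere.}
\end{equation}

\emph{Step 2.} We show that $p$ has degree at most one in $y$. If $n\ge3$, apply \eqref{plane} to the three pairs in an orthonormal triple. This gives $\partial_\eta^2p=0$ for every $\eta\in\fn$, as required.

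If $n=2$, then $d=\dim\fm\ge1$. Let $p_i$ be the part of $p$ of degree $i$ in $y$. It is harmonic in $y$ by \eqref{plane}. Take $S$ to be the metric on $\fm$, and evaluate the part of \eqref{cond} of degree $i$ in $y$ at a unit vector $y=\xi\perp\eta$. By \eqref{plane} and homogeneity,
\[
\Delta_vp_i(\xi,v)\ =\ -d\,\partial_\eta^2p_{i+2}(\xi,v)\ =\ d\,(i+2)(i+1)\,p_{i+2}(\xi,v).
\]
As functions of $\xi$ on the unit circle, the left side has frequency $i$ and the right side has frequency $i+2$. So both vanish, and $p_{i+2}=0$ for every $i\ge0$.

\emph{Step 3.} We now have
\[
p=q_0(v)+\sum_{c=1}^ny_c\,q_c(v)
\]
in an orthonormal basis $(\xi_c)$ of $\fn$. Here $q_0$ is invariant of even degree $m$, and each $q_c$ with $c\geq1$ is invariant of odd degree $m-1$.

Taking $y=0$ in \eqref{cond} gives $S(\partial)q_0=0$ for every invariant $S$ on $\fm$. Next let $X\in\fm$ be an invariant vector. Taking $S=\xi_c\otimes X+X\otimes\xi_c$ and $\eta=\xi_{c'}$ with $c'\ne c$ gives $\partial_Xq_c=0$.

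Since the action is quadratic, $q_0$ lies in the ideal generated by the invariant quadratic forms. Each $q_c$ with $c\geq1$ has odd degree, so it lies in the ideal generated by the invariant linear forms. Therefore $q_c(\partial)q_c=0$ for $c=0,\dots,n$. For a real homogeneous polynomial $q=\sum q_\alpha v^\alpha$ we have $q(\partial)q=\sum\alpha!\,q_\alpha^2$. Hence every $q_c$ vanishes.
\end{proof}

\appendix

\section{The asymptotic expansion and an example}\label{app}

\begin{proof}[Proof of Lemma \ref{wkb}]
Put $w=|d\phi|^2$ and $Y=-2\im\,\nabla\phi\cdot\nabla-\im\,\Delta_g\phi$. On $U$,
\[
\e^{-\im\tau\phi}(H-\lambda_j)\,\e^{\im\tau\phi}=\tau^2w+\tau Y+(H-\lambda_j).
\]
For $u\in E_j$ and any differential operator $A$, we have $(H-\lambda_j)Au=[H,A]u$. Set $A_{-1}=A_{-2}=0$ and $B_q=0$ for $q>\nu$, and define
\begin{equation}\label{rec}
wA_q=B_q-YA_{q-1}-[H,A_{q-2}].
\end{equation}
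These operators do not depend on $j$. Inductively, $A_q$ has order at most $q$, and the commutator has order at most $q-1$. At $x_0$ we have $w=1$, and $Y$ has principal symbol $2t$. So \eqref{rec} gives $(1+2t)a=b$.

For $J\ge\nu$ let $u_J=\e^{\im\tau\phi}\sum_{q\le J}\tau^{\nu-2-q}A_qu$. By \eqref{rec},
\[
(H-\lambda_j)u_J=W_\tau u+\e^{\im\tau\phi}r_J ,
\]
where $r_J=O(\tau^{\nu-1-J})$ in every $C^l$ norm. Applying $R_j$ gives
\[
R_jW_\tau u-u_J=-\Pi_ju_J-R_j(\e^{\im\tau\phi}r_J).
\]
The first term is $O(\tau^{-\infty})$ by integration by parts. The operator $R_j$ is bounded on every Sobolev space, so the second term is $O(\tau^{\nu-1-J+l+N})$ in $C^l$. Taking $J$ large proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
The obstruction is of the same kind as that for transitive actions in \cite{PR}. Let $\mathbb T^2=\R^2/2\pi\Z^2$, and let $G=\mathbb T^2\rtimes\Z_4$ act on it by translations and quarter turns. Let $M=S^n\times\mathbb T^2$, with $G$ acting trivially on $S^n$.

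A quarter turn fixes no nonzero vector and preserves only multiples of the Euclidean quadratic form. So every invariant metric has the form $g'+f^2|dx|^2$, with $g'$ a metric and $f$ a positive function on $S^n$. On functions $\psi\,\e^{\im\kappa\cdot x}$, with $\psi$ a function on $S^n$ and $\kappa\in\Z^2$, the Laplacian acts by an operator on $\psi$ that depends only on $|\kappa|^2$. The vectors $(5,0)$ and $(3,4)$ have equal length and lie in different $\Z_4$ orbits. Each eigenfunction $\psi$ for $|\kappa|^2=25$ therefore produces two orthogonal nonzero invariant subspaces of a single eigenspace.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Wigner} E.~P. Wigner, \emph{Group Theory and its Application to the Quantum Mechanics of Atomic Spectra} (Academic Press, 1959).

\bibitem{Arnold} V.~I. Arnold, ``Modes and quasimodes,'' Funct. Anal. Appl. \textbf{6}, 94--101 (1972).

\bibitem{Zelditch} S. Zelditch, ``On the generic spectrum of a Riemannian cover,'' Ann. Inst. Fourier \textbf{40}, 407--442 (1990).

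\bibitem{Yau} S.-T. Yau, ``Open problems in geometry,'' Proc. Sympos. Pure Math. \textbf{54}, Part 1, 1--28 (1993).

\bibitem{MS} R. Mavi and J. Schenker, ``Resonant tunneling in a system with correlated pure point spectrum,'' arXiv preprint (2017).

\bibitem{Albert} J.~H. Albert, ``Genericity of simple eigenvalues for elliptic PDE's,'' Proc. Amer. Math. Soc. \textbf{48}, 413--418 (1975).

\bibitem{Uhlenbeck} K. Uhlenbeck, ``Generic properties of eigenfunctions,'' Amer. J. Math. \textbf{98}, 1059--1078 (1976).

\bibitem{PS} Y. Privat and M. Sigalotti, ``The squares of the Laplacian-Dirichlet eigenfunctions are generically linearly independent,'' ESAIM Control Optim. Calc. Var. \textbf{16} (2010).

\bibitem{MaS} P. Mason and M. Sigalotti, ``Generic controllability properties for the bilinear Schr\"odinger equation,'' Comm. Partial Differential Equations \textbf{35} (2010).

\bibitem{JZ} J. Jung and S. Zelditch, ``Boundedness of the number of nodal domains for eigenfunctions of generic Kaluza--Klein 3-folds,'' Ann. Inst. Fourier \textbf{70} (2020).

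\bibitem{MG} M.~A.~M. Marrocos and J.~N.~V. Gomes, ``Generic spectrum of warped products and $G$-manifolds,'' J. Geom. Anal. \textbf{29} (2019).

\bibitem{CJLS} D. Cianci, C. Judge, S. Lin and C. Sutton, ``Spectral multiplicity and nodal domains of torus-invariant metrics,'' Int. Math. Res. Not. (2024).

\bibitem{Schueth} D. Schueth, ``Generic irreducibility of Laplace eigenspaces on certain compact Lie groups,'' Ann. Global Anal. Geom. \textbf{52} (2017).

\bibitem{PR} D. Petrecca and M. R\"oser, ``Irreducibility of the Laplacian eigenspaces of some homogeneous spaces,'' Math. Z. \textbf{291} (2019).

\bibitem{Henry} D. Henry, \emph{Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations} (Cambridge University Press, 2005).

\bibitem{Pereira} A.~L. Pereira, ``Eigenvalues of the Laplacian on symmetric regions,'' NoDEA Nonlinear Differential Equations Appl. \textbf{2} (1995).

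\bibitem{Bredon} G.~E. Bredon, \emph{Introduction to Compact Transformation Groups} (Academic Press, 1972).

\bibitem{Aronszajn} N. Aronszajn, ``A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order,'' J. Math. Pures Appl. \textbf{36}, 235--249 (1957).

\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed. (Springer, 1976).

\end{thebibliography}

\end{document}
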